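\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gd}{\Gamma^\dagger}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title[Periodic operators with an irrational flux]
{On the spectrum of a periodic Schr\"odinger operator
with an irrational magnetic flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Magnetic Schr\"odinger operator, absolute continuity, irrational flux}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger operator on $L_2(\R^3)$ with a periodic
electric potential and a constant magnetic field. For almost every field
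and every real-analytic or Gevrey potential we prove that the spectrum is
purely absolutely continuous at all sufficiently high energies, and at all
energies if the potential is small. In any bounded range of energies, small
periodic perturbations of the metric and of the magnetic field are also
allowed. The admissible fields are described by an explicit Diophantine
condition. Their fluxes are irrational, and no symmetry is required.
\end{abstract}

\maketitle

\section{Introduction and results}

An electron in a three-dimensional crystal placed in a magnetic field is
described by the operator
\begin{equation}\label{H}
H=\sum_{i,l=1}^3(D_i-A_i)g_{il}(D_l-A_l)+V,\qquad D=-i\nabla,
\end{equation}
where the real positive-definite matrix $\mathbf G=\{g_{il}\}$, the real
potential $V$ and the field $\mathbf B=\operatorname{curl}\mathbf A$ are
periodic with respect to a lattice $\Gamma$. If $\mathbf A$ itself is
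periodic and the coefficients are smooth, then absolute continuity of the
spectrum is known for constant $\mathbf G$ (L.~Thomas \cite{Th} for
$\mathbf A=0$, A.~Sobolev \cite{So} in general), and for reflection
symmetric operators (L.~Friedlander \cite{Fr}). A survey can be found in
\cite{Ku}.

When the mean value of $\mathbf B$ is not zero, the arithmetic of the
fluxes through the faces of the period cell becomes important. For rational
fluxes the Floquet--Bloch theory is still available. The constant field was
studied in this setting in \cite{GMC}, and N.~Filonov and A.~Sobolev
\cite{FS} proved absolute continuity for reflection symmetric operators
\eqref{H}. The nature of the spectrum for an irrational flux was left open
in \cite{FS}.

For irrational fluxes there are no band functions, and it is not clear what
to expect. The standard two-dimensional model, Harper's operator, has purely
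singular continuous spectrum, see \cite{Ji}. Computations in \cite{KA}
exhibit similar fractal spectra in three dimensions when the field is
tilted. To our knowledge, absolute continuity for irrational fluxes has been
established only when the problem reduces to a lower dimension. In this
paper we prove it for almost every field, at high energies or for small
perturbations.

We now state the assumptions. Write $\mathbf A=\mathbf a_0+\mathbf a$, where
$\mathbf a$ is periodic, $\mathbf a_0$ is linear and
$\mathbf B_0=\operatorname{curl}\mathbf a_0\ne0$. Let $\Gd$ be the dual
lattice. For a periodic function $f=\sum_{m\in\Gd}\hat f(m)e^{im\cdot x}$
and $\alpha\in(0,1]$ put
\[
|f|_\alpha=\sum_{m\in\Gd}|\hat f(m)|\,e^{|m|^\alpha}.
\]
This norm is submultiplicative. It is finite for some $\alpha$ whenever $f$
is real-analytic or belongs to a Gevrey class.

Choose a basis $m^{(1)},m^{(2)},m^{(3)}$ of $\Gd$ and set
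\[
\omega_i=(2|\mathbf B_0|^3)^{-1/2}\,m^{(i)}\cdot\mathbf B_0,\qquad i=1,2,3.
\]
Up to a common factor these are the three fluxes. We call $\mathbf B_0$
\emph{Diophantine} if, for some $c>0$ and $\sigma\ge1$,
\begin{equation}\label{dio}
\dist\Big(\sum_{i,l=1}^3q_{il}\omega_i\omega_l,\ \Z\Big)\ge c|q|^{-\sigma},
\qquad |m\times\mathbf B_0|\ge c|m|^{-\sigma},
\end{equation}
for all non-zero symmetric integer matrices $q$ and all non-zero $m\in\Gd$.

Almost every $\mathbf B_0\in\R^3$ is Diophantine. Indeed,
$\mathbf B_0\mapsto\omega$ is a diffeomorphism of $\R^3\setminus\{0\}$. In a
compact subset of $\R^3\setminus\{0\}$ the two left-hand sides in
\eqref{dio} are less than $\delta$ on sets of measure $O(|q|\delta^{1/2})$
and $O(\delta^2)$ respectively. Hence the Borel--Cantelli lemma applies with
$\sigma=15$.

\begin{theorem}\label{t1}
Let $\mathbf B_0$ be Diophantine, and let $V$ be real and periodic with
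$|V|_\alpha<\infty$ for some $\alpha\in(0,1]$. Then the spectrum of
$(D-\mathbf a_0)^2+V$ is purely absolutely continuous on a half-line
$(\lambda_0,\infty)$. If $|V|_\alpha$ is less than a positive constant
depending only on $\Gamma,\mathbf B_0,\alpha$, then the whole spectrum is
purely absolutely continuous.
\end{theorem}

This is the case $\mathbf G=\mathbf I$, $\mathbf a=0$ of a result for the
general operator \eqref{H}. A linear change of variables, a gauge
transformation and a shift of the energy reduce \eqref{H} to an operator
with
\begin{equation}\label{means}
\hat{\mathbf G}(0)=\mathbf I,\qquad \hat{\mathbf a}(0)=0,\qquad \hat V(0)=0.
\end{equation}
We write $\jb t=1+|t|$ and fix $\theta=1/500$.

\begin{theorem}\label{t2}
Let $\mathbf B_0$ be Diophantine and $\alpha\in(0,1]$. There is a number
$\eps_0=\eps_0(\Gamma,\mathbf B_0,\alpha)>0$ such that every operator
\eqref{H} satisfying \eqref{means} has purely absolutely continuous spectrum
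in the open set
\[
\mathcal O=\big\{\lambda\in\R:\
\jb\lambda|\mathbf G-\mathbf I|_\alpha+\jb\lambda^{1/2}|\mathbf a|_\alpha
+|V|_\alpha<\eps_0\jb\lambda^\theta\big\}.
\]
\end{theorem}

The set of admissible fields in Theorem \ref{t1} does not depend on $V$, and
no exceptional energies are removed. The theorems leave two questions open.
They do not exclude singular spectrum at low energies when $V$ is large.
They also do not cover non-Diophantine fields, such as a field with
irrational flux directed along a lattice vector, which is the geometry of
\cite{FS}.

Theorem \ref{t1} is an analogue of L.~H.~Eliasson's theorem \cite{El} on
one-dimensional quasi-periodic operators. For multidimensional
quasi-periodic operators without magnetic field, Yu.~Karpeshina,
L.~Parnovski and R.~Shterenberg \cite{KPS} showed that generically the
absolutely continuous spectrum contains a half-line.

We pass to an operator on $\Gd$ with a one-dimensional phase, as in Aubry
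duality. At energy $\lambda$ about $\lambda$ Landau levels take part, and
they are coupled. The coupling is weak by Lemma \ref{sigma}, and resonances
between the levels are sparse by Lemma \ref{four}. This starts an induction
over scales based on a Cartan-type estimate, in the manner of J.~Bourgain
\cite{Bo}. The use of sparse resonances at complex energies is familiar from
bounds on quantum dynamics, see \cite{Li}. The last step amounts to absolute
continuity of a density of states. For scalar quasi-periodic operators such
results were obtained in \cite{GS} by eliminating double resonances, and in
\cite{WXYZ} by reducibility. We use instead fast approximation by algebraic
measures of small degree. The idea of discarding eigenvalue branches of
small slope by means of continuity of the density of states is close to
arguments in \cite{GS} and \cite{HSY}.

The letters $C,c$ stand for positive constants. In Sections
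\ref{s2}--\ref{s4} they depend only on $\Gamma,\mathbf B_0,\alpha$.

\section{Direct integral decomposition}\label{s2}

After a rotation, a dilation by $\sqrt{2|\mathbf B_0|}$ and a gauge
transformation we may assume that $\mathbf B_0=(0,0,1/2)$ and
$\mathbf a_0=(-x_2/2,0,0)$. We keep the symbols $|\cdot|_\alpha$ and
$\mathcal O$ for the rescaled norm and set. Now $\omega_i$ is the third
component of $m^{(i)}$. If $m=\sum\nu_im^{(i)}\ne0$, then \eqref{dio} with
$q=\nu\nu^T$ gives
\begin{equation}\label{dio2}
|m_3|\ge c|m|^{-\sigma},\qquad |(m_1,m_2)|\ge c|m|^{-\sigma}.
\end{equation}

Put $\Pi_0=I$ and $(\Pi_1,\Pi_2,\Pi_3)=(D_1+x_2/2,D_2,D_3)$. Then
\[
H=\sum_{i=1}^3\Pi_i^2+\sum_{i,l=0}^3\Pi_iw_{il}\Pi_l,
\]
where $w_{00}=\mathbf G\mathbf a\cdot\mathbf a+V$, and
$w_{il}=g_{il}-\delta_{il}$, $w_{i0}=w_{0i}=-(\mathbf G\mathbf a)_i$ for
$i,l\ge1$. Let $\kappa_0=0$ and $\kappa_1=\kappa_2=\kappa_3=1/2$. For
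$\lambda\in\mathcal O$, $\Lambda=\jb\lambda$ and $\eps_0\le1$, the
definition of $\mathcal O$ and \eqref{means} imply
\begin{equation}\label{w}
|w_{il}|_\alpha\le C\eps_0\Lambda^{\theta-\kappa_i-\kappa_l},\qquad
|\hat w_{il}(0)|\le C\eps_0\Lambda^{-\theta-\kappa_i-\kappa_l}.
\end{equation}
We assume that $\mathcal O$ is not empty, so that
$|\mathbf G-\mathbf I|_\alpha<\eps_0$. All self-adjoint operators below are
defined by their quadratic forms.

Let $H_t$ be the operator with the coefficients $w_{il}(x+t)$. A translation
followed by a gauge transformation makes it unitarily equivalent to $H$.
Consider
\[
\mathbb H=\int^\oplus_{\R^3/\Gamma}H_t\,dt .
\]
Take $x+t$ as the new variable on the torus and expand in the Fourier series
in this variable. Then apply the Fourier transform
$(x_1,x_3)\to(\xi,k)$ and put $y=x_2+2\xi$. The result does not depend on
$\xi$, and we obtain the unitary equivalence
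\begin{equation}\label{dual}
\mathbb H\cong\int^\oplus_{\R^2}H(k)\,d\xi\,dk .
\end{equation}
Here $H(k)=H_0(k)+W(k)$ acts in $\ell_2(\Gd;L_2(\R))$ and has the blocks
\begin{gather*}
H_0(k)_{nn'}=\delta_{nn'}\sum_{i=1}^3\Pi_{n,i}^2,\qquad
W(k)_{nn'}=\sum_{i,l=0}^3\hat w_{il}(n-n')\,\Pi_{n,i}\Pi_{n',l},\\
\Pi_{n,0}=I,\quad \Pi_{n,1}=y/2+n_1,\quad \Pi_{n,2}=D_y+n_2,\quad
\Pi_{n,3}=k+n_3 .
\end{gather*}
We call the points $n\in\Gd$ \emph{sites}, and denote by $P_n$ the
projection onto the copy of $L_2(\R)$ at the site $n$. The unitary operators
$\tau_m=\exp\big(i(m_2y-2m_1D_y)\big)$ give the covariance relation
\begin{equation}\label{cov}
H(k)_{n+m,\,n'+m}=\tau_m^*\,H(k+m_3)_{nn'}\,\tau_m,
\end{equation}
and the same relation holds for $H_0$.

Let $e_j$, $j\ge0$, be the normalized real eigenfunctions of
$\mathcal N=D_y^2+y^2/4$, with the eigenvalues $j+1/2$. Denote by $e_{n,j}$
the function $\tau_n^*e_j$ placed at the site $n$. These vectors form an
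orthonormal basis, and
\[
(H_0(k)-\lambda)e_{n,j}=d_{n,j}(k)e_{n,j},\qquad
d_{n,j}(k)=j+\tfrac12+(k+n_3)^2-\lambda .
\]

\begin{theorem}\label{t3}
Let $\eps_0$ be sufficiently small. Let $\mathcal K\subset\R$ be an interval
of length one, and let $\phi$ be one of the vectors $e_{0,j}$. Then the
measure
\[
\mu(S)=\int_{\mathcal K}\big(\mathbf 1_S(H(k))\phi,\phi\big)\,dk
\]
is absolutely continuous on $\mathcal O$.
\end{theorem}

\begin{proof}[Derivation of Theorem \ref{t2} from Theorem \ref{t3}]
Let $S\subset\mathcal O$ be a Borel set of Lebesgue measure zero. By Theorem
\ref{t3}, $\mathbf 1_S(H(k))P_0=0$ for a.e.\ $k\in\R$. By \eqref{cov} the
same is true with $P_n$ in place of $P_0$, for each $n$. Hence
$\mathbf 1_S(\mathbb H)=0$ by \eqref{dual}. Thus $\mathbf 1_S(H_t)=0$ for
a.e.\ $t$, and therefore $\mathbf 1_S(H)=0$.
\end{proof}

\section{Associated matrix pencil}\label{s3}

In this section and the next we fix $\lambda\in\mathcal O$ and write
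$\Lambda=\jb\lambda$, $\beta=\alpha/2$. For real $k$ let
$\Sigma(k)=\jb{H_0(k)-\lambda}^{-1/2}$, and let $\Sigma_n$ be the diagonal
blocks of this operator. For complex $z$ with $|z|\le1$ define
\[
T(k,z)=\Sigma(k)\big(H(k+z)-\lambda\big)\Sigma(k)=T_0(k,z)+Q(k,z),
\]
where $Q=\Sigma(k)W(k+z)\Sigma(k)$. This is a quadratic polynomial in $z$.
The operator $T_0$ is diagonal, with the entries
$d_{n,j}(k+z)/\jb{d_{n,j}(k)}$. Since
$(k+n_3)^2\le\Lambda\jb{d_{n,j}(k)}$, we have
\begin{equation}\label{shift}
|d_{n,j}(k+z)-d_{n,j}(k)|\le(2|k+n_3|+1)|z|
\le3\Lambda^{1/2}|z|\jb{d_{n,j}(k)}.
\end{equation}
Our aim is to show that $Q$ is small, even though $V$ need not be.

\begin{lemma}\label{herm}
If $\rho=|(m_1,m_2)|>0$, then
\[
|(\tau_me_j,e_l)|\le C\rho^{-1/6}\big(1+\max(j,l)\big)^{-1/36}.
\]
\end{lemma}

\begin{proof}
As $\tau_m^*=\tau_{-m}$, we may assume that $j\ge l$. Put
$\chi(r)=\int e^{iry}e_j(y)^2dy$, so that $|\chi|\le1$. The classical bound
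$\|e_j\|_\infty\le C(1+j)^{-1/12}$ (see \cite{Sz}, \S8.91) and Plancherel's
theorem give
\[
\int|\chi|^3dr\le\int|\chi|^2dr=2\pi\int e_j^4\,dy\le C(1+j)^{-1/6}.
\]
Conjugation of $\tau_m$ by $e^{it\mathcal N}$ rotates $(m_1,m_2)$ by the
angle $t$, and $\tau_m^*\tau_{m'}$ equals $\tau_{m'-m}$ up to a unimodular
factor. Consequently, for $u=\tau_me_j$,
\[
|(e^{it\mathcal N}u,u)|=|\chi(2\rho\sin(t/2))|.
\]
The number $|(u,e_l)|^2$ is a Fourier coefficient of
$e^{-it/2}(e^{it\mathcal N}u,u)$. Hence, by H\"older's inequality,
\[
|(u,e_l)|^2\le\frac2\pi\int_0^1\frac{|\chi(2\rho s)|}{\sqrt{1-s^2}}\,ds
\le C\big(\rho^{-1}(1+j)^{-1/6}\big)^{1/3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{sigma}
For all real $k$ and $n\ne n'$ we have
$\|\Sigma_n\Sigma_{n'}\|\le C|n-n'|^C\Lambda^{-2\theta}$.
\end{lemma}

\begin{proof}
Put $m=n-n'$ and $t=\Lambda^{1/120}$. Let $E_n$ be the projection in
$L_2(\R)$ onto the span of those $\tau_n^*e_j$ for which
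$|d_{n,j}(k)|\le t$. Its rank is at most $3t$, and
\[
\|\Sigma_n\Sigma_{n'}\|\le\|E_nE_{n'}\|+2t^{-1/2}.
\]
Suppose that $|d_{n,j}(k)|\le t$ and $|d_{n',l}(k)|\le t$. Put $x=k+n_3$,
$x'=k+n_3'$ and $J=2t(1+\max(j,l))$. Both $x^2$ and $x'^2$ lie within $J$ of
$\lambda$, so $|m_3|\,|x+x'|\le2J$. By \eqref{dio2},
$|x|\le CJ|m|^\sigma$, whence $\Lambda\le CJ^2|m|^{2\sigma}$. Thus
\[
1+\max(j,l)\ge c\Lambda^{1/2}t^{-1}|m|^{-\sigma}.
\]
Lemma \ref{herm} and \eqref{dio2} now yield
\[
\|E_nE_{n'}\|\le C|m|^C\,t^{37/36}\Lambda^{-1/72}\le C|m|^C\Lambda^{-1/240}.
\]
It remains to note that $t^{-1/2}=\Lambda^{-1/240}\le\Lambda^{-2\theta}$.
\end{proof}

\begin{lemma}\label{small}
There is a function $Q^\sharp$ on $\Gd$ such that
$\|Q(k,z)_{nn'}\|\le Q^\sharp(n-n')$ for all real $k$ and $|z|\le1$, and
\[
\sum_mQ^\sharp(m)e^{|m|^\beta}\le\eps:=C_1\eps_0\Lambda^{-\theta}.
\]
\end{lemma}

\begin{proof}
For $i\ge1$ the operator $\Pi_{n,i}$, taken at $k+z$, is tridiagonal in the
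basis $\tau_n^*e_j$. The entries in its $j$-th row do not exceed
$C(\Lambda^{1/2}+\jb{d_{n,j}(k)}^{1/2})$. Moreover,
$\jb{d_{n,j\pm1}(k)}\ge\jb{d_{n,j}(k)}/2$. Therefore
$\Pi_{n,i}\Sigma_n=(\Lambda^{1/2}\Sigma_n+I)X$ with $\|X\|\le C$. Using this
representation and its adjoint, we get for $0\le i,l\le3$
\[
\|\Sigma_n\Pi_{n,i}\Pi_{n',l}\Sigma_{n'}\|
\le C\Lambda^{\kappa_i+\kappa_l}
\big(\|\Sigma_n\Sigma_{n'}\|+\Lambda^{-1/2}\big).
\]
For $n\ne n'$ apply Lemma \ref{sigma} and the first bound in \eqref{w}. The
factor $|m|^Ce^{|m|^\beta}$ is absorbed by the norm $|\cdot|_\alpha$, as
$\beta<\alpha$. For $n=n'$ use $\|\Sigma_n\|\le1$ and the second bound in
\eqref{w}.
\end{proof}

From now on $\eps_0$ is small, and in particular $C_1\eps_0\le1$. Then
$\eps$ is as small as we please, uniformly in $\lambda$, and
\begin{equation}\label{Leps}
\Lambda\le\eps^{-1/\theta}.
\end{equation}

\section{Local inverses}\label{s4}

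\subsection{General facts}

For $0<\gamma\le1$ let $\mathcal A_\gamma$ be the Banach algebra of block
matrices with the norm
\[
\|X\|_\gamma=\sup_{n'}\sum_n\|X_{nn'}\|\,e^{\gamma|n-n'|^\beta}
=\sup_{n'}\|XP_{n'}\|_\gamma .
\]
By \eqref{shift} and Lemma \ref{small}, $\|Q\|_\gamma\le\eps$ and
$\|T\|_\gamma\le5\Lambda^{1/2}$.

Let $\pi\le P_n$ be an orthogonal projection of rank $0$ or $1$. A column
$X=XP_n\in\mathcal A_\gamma$ is called a \emph{local inverse of $T$ at the
site $n$ with defect $\pi$} if
\[
\|TX-(P_n-\pi)\|_\gamma\le1/2 .
\]
If all entries of $T_0$ at the site $n$, except possibly the one
corresponding to $\pi$, are at least $2\eps$ in modulus, then
$T_0^{-1}(P_n-\pi)$ is a local inverse for every $\gamma$. We call it
\emph{elementary}.

At each site at most one $j$ satisfies $|d_{n,j}(k)|\le1/4$. Together with
\eqref{shift} this gives the following fact.

\begin{itemize}
\item[(E)] In the disc $|z|<\Lambda^{-1/2}/30$ the pencil $T(k,z)$ has at
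every site a holomorphic elementary local inverse of norm at most $10$, with
a defect independent of $z$. The defect is zero if
$|k+n_3|\ge\Lambda^{1/2}$.
\end{itemize}

The next lemma removes the defects when there are few of them.

\begin{lemma}\label{cartan}
Let $0<s\le1/8$, $K\ge2$, $L\ge1$, and let $M\ge1$ be an integer. Let $T(z)$
be a holomorphic $\mathcal A_\gamma$-valued function in the disc $|z|<8s$,
with $\|T(z)\|_\gamma\le K$. Suppose that
\begin{enumerate}
\item[(a)] at each site $|n|\le L$ it has a local inverse of norm at most
$K$, holomorphic in this disc, with a constant defect $\pi_n$, and at most
$M$ of these defects are non-zero;
\item[(b)] for some $z_1$ with $|z_1|\le s$ the matrix $T(z_1)$ has at each
site $|n|\le L$ a local inverse of norm at most $K$ with zero defect.
\end{enumerate}
Put $L_1=L/(M+1)$ and $N=C_2M\log K$, where $C_2$ is a large absolute
constant. Then there are a set $Z\subset\C$ of at most $N$ points and a
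column $X(z)=X(z)P_0$, holomorphic in $\{|z|<2s\}\setminus Z$, such that
\[
\|X(z)\|_{\gamma'}\le r^{-N},\qquad
\|T(z)X(z)-P_0\|_{\gamma'}\le r^{-N}\exp(-\gamma L_1^\beta/2),
\]
whenever $0<r\le1/2$, $\dist(z,Z)>r$ and
$\gamma'\le\min(\gamma/2,L^{-\beta})$.
\end{lemma}

\begin{proof}
Let $R(z)$ be the sum of the columns from (a). Put
\[
P^{\rm out}=\sum_{|n|>L}P_n,\qquad P=P^{\rm out}+\sum_{|n|\le L}\pi_n,\qquad
E=TR-I+P .
\]
Then $\|E\|_\gamma\le1/2$ and $EP^{\rm out}=0$. Hence $U=(I+E)^{-1}$
satisfies
\[
\|U\|_\gamma\le2,\qquad TRU=I-PU,\qquad UP^{\rm out}=P^{\rm out}.
\]
In the same way (b) gives constant matrices $R_1,U_1$ with
$T(z_1)R_1U_1=I-P^{\rm out}U_1$. Define
\[
Y=U(I-TR_1U_1),\qquad \tilde R=R_1U_1+RY .
\]
These functions are holomorphic, their norms do not exceed $K^C$, and
\[
T\tilde R=I-PY,\qquad Y(z_1)=P^{\rm out}U_1 .
\]

For some $\rho\in\{0,L_1,\dots,ML_1\}$ the shell $\rho<|n|\le\rho+L_1$
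contains no non-zero defects. Put $P'=\sum_{|n|\le\rho}\pi_n$, and regard
$F=P'-P'YP'$ as a matrix of size at most $M$ acting in the range of $P'$.
Its determinant $f$ and all its minors are bounded by $K^{CM}$. Since
$P'Y(z_1)=0$, we have $f(z_1)=1$. (If $P'=0$, put $f=1$.)

Where $f\ne0$, set
\[
X_0=P_0+F^{-1}P'YP_0,\qquad X=\tilde RX_0 .
\]
Then $(I-P'Y)X_0=P_0$, so that
\[
TX-P_0=-(P-P')YX_0 .
\]
The column $X_0$ is supported in the ball $|n|\le\rho$, where
$e^{\gamma'|n|^\beta}\le e$. By Cramer's rule
$\|X_0\|_{\gamma'}\le K^{CM}/|f|$. The projection $P-P'$ is supported in
$|n|>\rho+L_1$, so only the blocks $Y_{nn'}$ with $|n-n'|\ge L_1$ enter the
last formula. Thus
\begin{equation}\label{cramer}
\|X\|_{\gamma'}\le\frac{K^{CM}}{|f|},\qquad
\|TX-P_0\|_{\gamma'}\le\frac{K^{CM}}{|f|}\exp(-\gamma L_1^\beta/2).
\end{equation}

It remains to estimate $f$ from below. Let $Z$ be the set of its zeros in
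the disc $|z-z_1|<5s$. Jensen's formula in the disc $|z-z_1|<7s$ shows that
there are at most $CM\log K$ of them, counted with multiplicity. Divide $f$
by the Blaschke product of these zeros for the disc $|z-z_1|<5s$. The
quotient has no zeros there, is bounded by $K^{CM}$, and has modulus at
least $1$ at $z_1$. By Harnack's inequality its modulus is at least
$K^{-CM}$ for $|z-z_1|\le3s$. For such $z$ each Blaschke factor has modulus
at least $\dist(z,Z)/(8s)\ge r$. Hence $|f(z)|\ge K^{-CM}r^{CM\log K}$, and
the claim follows from \eqref{cramer}.
\end{proof}

\subsection{Diophantine fields}

Fix the exponents
\[
A=1+5/\beta,\qquad p=(\sigma+21)A+3 .
\]
For a positive integer $\ell$ consider the following property.

\begin{itemize}
\item[$\mathcal P(\ell)$:] There is a set $Z\subset\C$ of at most $\ell$
points such that for every real $k$ the pencil $T(k,z)$ has at the site $0$
a local inverse in $\mathcal A_{1/\ell}$, with zero defect and norm at most
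$e^\ell$, holomorphic on the set
\[
\{z:\ |z|<\ell^{2-p},\ \dist(k+z,Z)>\ell^{-p}\}.
\]
\end{itemize}
By \eqref{cov} the same then holds at every site $n$, with $k+z$ replaced by
$k+n_3+z$.

\begin{theorem}\label{t4}
If $\eps_0$ is sufficiently small, then $\mathcal P(\ell)$ holds for all
$\ell\ge\ell_0^{2p}$, where $\ell_0=\lceil\eps^{-2/\theta}\rceil$.
\end{theorem}

The proof rests on two lemmas.

\begin{lemma}\label{patch}
Let $0<h\le\Lambda^{-1/2}/30$. Suppose that for each $|k|\le\Lambda^{1/2}$
the pencil $T(k,\cdot)$ satisfies the conditions of Lemma \ref{cartan} with
some $s\ge h$, and with $\gamma,K,L,M$ independent of $k$. Then
$\mathcal P(\ell)$ holds provided that
\begin{equation}\label{cond}
\ell\ge3\Lambda^{1/2}h^{-1}N+2\gamma^{-1}+L,\qquad
4\ell^{pN}\le\min\big\{e^\ell,\ \exp(\gamma L_1^\beta/2)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\ell^{2-p}\le h$, so for $|k|>\Lambda^{1/2}$ it suffices to use
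(E). Apply Lemma \ref{cartan} with $r=\ell^{-p}$ and $\gamma'=1/\ell$ at the
points $k_i\in h\Z$, $|k_i|\le\Lambda^{1/2}$. This gives sets $Z_i$ and
columns $X_i$. The set $Z=\bigcup_i(k_i+Z_i)$ has at most $\ell$ points.

Given $|k|\le\Lambda^{1/2}$, choose $k_i$ with $|k-k_i|\le h$. Then
\[
T(k,z)=J\,T(k_i,z+k-k_i)\,J,\qquad J=\Sigma(k)\Sigma(k_i)^{-1}.
\]
By \eqref{shift} the diagonal matrices $J^{\pm1}$ have norms at most
$\sqrt2$. In view of \eqref{cond}, $J^{-1}X_i(z+k-k_i)J^{-1}$ is the
required local inverse.
\end{proof}

\begin{lemma}\label{four}
Let $\delta>0$ be sufficiently small and $L=\delta^{-1/(5\sigma+4)}$. For
every real $k$ there are at most four pairs $(n,j)$ with $|n|\le L$ and
$|d_{n,j}(k)|\le\delta$.
\end{lemma}

\begin{proof}
Suppose that there are five such pairs. Their sites are distinct. Let
$\nu^1,\dots,\nu^5\in\Z^3$ be the coordinates of these sites in the chosen
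basis of $\Gd$. By Cramer's rule the solutions of the system
\[
\sum_ib_i=0,\qquad\sum_ib_i\nu^i=0
\]
are spanned by integer vectors $b$ with $|b|\le CL^3$. For at least one of
these vectors the matrix $q=\sum_ib_i\nu^i(\nu^i)^T$ is non-zero. Otherwise
every quadratic polynomial would coincide on the five points with an affine
function. The restrictions of affine functions would then form a unital
algebra separating the five points. Such an algebra has dimension five,
which is impossible.

Now sum the five numbers
$d_{n,j}(k)=j+\frac12-\lambda+(k+\nu\cdot\omega)^2$ with the weights $b_i$.
The terms containing $k$ or $\frac12-\lambda$ cancel, so
\[
\dist(q\omega\cdot\omega,\Z)\le CL^3\delta=CL^{-5\sigma-1}.
\]
As $|q|\le CL^5$, this contradicts \eqref{dio} for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
\emph{The first scale.} Put $\delta=\eps^{1/4}$ and
$L=\delta^{-1/(5\sigma+4)}$. For $|k|\le\Lambda^{1/2}$ put
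\[
s=\frac{\delta}{100(|k|+L)} .
\]
Call the pairs from Lemma \ref{four} resonant. If $|n|\le L$ and $|z|<8s$,
then $|d_{n,j}(k+z)-d_{n,j}(k)|\le\delta/4$ by \eqref{shift}. Hence the
non-resonant entries of $T_0(k,z)$ at these sites are at least
$\delta/4\ge2\eps$ in modulus. The elementary local inverses therefore
satisfy condition (a) of Lemma \ref{cartan} with $M=4$.

To check (b) it suffices to find $z_1$ such that
$|d_{n,j}(k+z_1)|\ge4\eps$ for all resonant pairs. If $|k|\ge2L$, take
$z_1=is$. Then
\[
|\operatorname{Im}d_{n,j}(k+is)|=2|k+n_3|s\ge\delta/150\ge4\eps .
\]
Let $|k|<2L$. The resonant functions $d_{n,j}(k+z)$ are monic quadratic
polynomials in $z$, with at most eight roots in all. Comparing areas, we
find a point $|z_1|\le s$ at distance at least $s/3$ from these roots. Then
\[
|d_{n,j}(k+z_1)|\ge s^2/9\ge c\delta^2L^{-2}\ge c\delta^3\ge4\eps .
\]

By \eqref{Leps}, Lemma \ref{patch} applies with $\gamma=1$, $M=4$,
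$K=\eps^{-1/\theta}$ and $h=\eps^{1/\theta}$. Here $N=C\log(1/\eps)$, so
\[
\Lambda^{1/2}h^{-1}N\le C\eps^{-3/(2\theta)}\log(1/\eps),\qquad
\ell_0^{pN}\le\exp\big(C\log^2(1/\eps)\big).
\]
Since $L$ is a fixed positive power of $1/\eps$ and $L\le1/\eps$, the
conditions \eqref{cond} hold for $\ell=\ell_0$ when $\eps$ is small. This
proves $\mathcal P(\ell_0)$.

\emph{Passing to larger scales.} Suppose that $\mathcal P(\ell)$ holds with
a set $Z$, for some $\ell\ge\ell_0$. Note that $\Lambda\le\ell$. Put
\[
s=h=2\ell^{1-p},\quad L=\ell^A,\quad M=\ell,\quad K=e^\ell,\quad
\gamma=1/\ell .
\]
By \eqref{dio2}, two distinct sites in the ball $|n|\le L$ satisfy
$|n_3-n_3'|\ge c\ell^{-\sigma A}>18s$. Therefore, for every real $k$,
\begin{equation}\label{sparse}
\#\{|n|\le\ell^A:\ \dist(k+n_3,Z)\le9s\}\le\ell .
\end{equation}
At these sites we use (E). At all other sites of the ball,
$\mathcal P(\ell)$ provides local inverses with zero defect in the whole
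disc $|z|<8s$. Thus (a) holds. Next, choose $t\in[-s,s]$ so that
$|t-\operatorname{Im}\zeta|>\ell^{-p}$ for all $\zeta\in Z$. Then
$\mathcal P(\ell)$ gives (b) with $z_1=it$.

Now $N=C_2\ell^2$ and $\gamma L_1^\beta/2\ge\ell^4/4$. If
$\ell^{2p}\le\ell'\le\ell^{8p^2}$, then
\[
3\Lambda^{1/2}h^{-1}N+2\gamma^{-1}+L\le C\ell^{p+2}\le\ell',\qquad
(\ell')^{pN}\le\exp(C\ell^2\log\ell).
\]
Hence Lemma \ref{patch} gives $\mathcal P(\ell')$ for all such integers
$\ell'$.

Taking $\ell=\ell_0$ covers the range
$\ell_0^{2p}\le\ell'\le\ell_0^{8p^2}$. Larger $\ell'$ are obtained by
induction, with $\ell=\lfloor(\ell')^{1/(2p)}\rfloor$.
\end{proof}

\section{Proof of the main result}\label{s5}

Theorem \ref{t4} will allow us to replace $H(k)$ by a matrix whose size is a
power of $\ell$, at the exponentially fine resolution $e^{-4\ell}$ in
energy. We begin with such matrices.

\subsection{An abstract lemma}

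\begin{lemma}\label{alg}
Let $\mathsf M(k)$ be a $d\times d$ matrix polynomial of degree at most two,
Hermitian for real $k$. Let $\phi$ be a unit vector, $\mathcal K$ an
interval of length one, and
\[
\nu(S)=\int_{\mathcal K}\big(\mathbf 1_S(\mathsf M(k))\phi,\phi\big)\,dk .
\]
For each $\delta>0$ there is a decomposition $\nu=\nu'+\nu''$ into positive
measures such that
\begin{enumerate}
\item $\nu'$ has a density whose total variation on $\R$ is at most
$Cd^3/\delta$;
\item $\nu''$ is supported on at most $Cd^3$ closed intervals of length at
most $\delta$.
\end{enumerate}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
By Rellich's theorem (\cite{K}, Ch.~II, \S6),
$\mathsf M(k)=\sum_i\lambda_i(k)E_i(k)$, where the eigenvalues $\lambda_i$
are distinct real-analytic functions and the orthogonal projections $E_i$
are real-analytic. Put $\rho_i=(E_i\phi,\phi)\in[0,1]$. The measure $\nu$ is
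the sum of the images of the measures $\rho_i\,dk$ under the maps
$\lambda_i$.

The functions
\[
\Delta(k,x)=\det(x-\mathsf M(k)),\qquad
\Theta(k,x)=\Delta(k,x)\big((x-\mathsf M(k))^{-1}\phi,\phi\big)
\]
are polynomials of total degree at most $2d$. Fix $i$ and let $r$ be the
rank of $E_i$. On the curve $x=\lambda_i(k)$ the function
$\partial_x^r\Delta$ does not vanish identically, and
\[
\lambda_i'\,\partial_x^r\Delta=-\partial_k\partial_x^{r-1}\Delta,\qquad
\rho_i\,\partial_x^r\Delta=r\,\partial_x^{r-1}\Theta .
\]
By analyticity this curve lies in the zero set of one irreducible factor of
$\Delta$. B\'ezout's theorem therefore shows that any linear combination of
$1,\lambda_i',\rho_i$ either vanishes identically or has at most $4d^2$
zeros.

In particular, $\mathcal K$ splits, up to finitely many points, into at most
$9d^2$ intervals on each of which either $|\lambda_i'|\le\delta$ or
$|\lambda_i'|>\delta$. The images of intervals of the first kind have length
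at most $\delta$, and we include their contribution in $\nu''$.

An interval of the second kind contributes the density
$(\rho_i/|\lambda_i'|)\circ\lambda_i^{-1}$, which is bounded by $1/\delta$.
The function $\rho_i/\lambda_i'$ is either constant or takes each value at
most $4d^2$ times. Hence the sum of its variations over these intervals is
at most $8d^2/\delta$. The jumps at the endpoints add at most
$18d^2/\delta$. Summation over $i$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

Fix compact intervals $\mathcal I\subset\mathcal I'\subset\mathcal O$, with
$\mathcal I$ in the interior of $\mathcal I'$. Constants may now depend also
on $\mathcal I,\mathcal I',\mathcal K,\phi$. By Theorem \ref{t4}, for all
large $\ell$ the property $\mathcal P(\ell)$ holds at every
$\lambda\in\mathcal I'$, with a set $Z$ depending on $\lambda$.

Put $L=\ell^A$, and let $H_L(k)$ be the compression of $H(k)$ to the sites
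$|n|\le L$. Let $\mathsf M_\ell(k)$ be its further compression to the span
of the unshifted functions $e_j$, $j\le2L^3$, at each of these sites. This
is a quadratic matrix polynomial of size $d\le CL^6$, and it does not depend
on $\lambda$. Put
\[
g(k,\zeta)=\big((H(k)-\zeta)^{-1}\phi,\phi\big),\qquad
g_\ell(k,\zeta)=\big((\mathsf M_\ell(k)-\zeta)^{-1}\phi,\phi\big).
\]

\begin{lemma}\label{approx}
Let $\ell$ be large, and let $\zeta=\lambda+i\eta$ with
$\lambda\in\mathcal I'$ and $e^{-5\ell}\le\eta\le e^{-2\ell}$. Then
\begin{enumerate}
\item $|g(k,\zeta)|\le5e^\ell$ for all $k\in\mathcal K$ outside a set of
measure at most $CL^3\ell^{1-p}$;
\item $|g(k,\zeta)-g_\ell(k,\zeta)|\le e^{-\ell}$ for all $k\in\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma(k)$, $T=T(k,0)$, $Q=Q(k,0)$ and $\gamma=1/\ell$. By
Lemma \ref{small} the operator norm of $Q$ is at most $\eps$. Hence $T$ is a
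bounded self-adjoint operator, and $H(k)\ge\frac12H_0(k)-C$. It follows that
\begin{equation}\label{form}
\|\Sigma^{-1}(H(k)-\zeta)^{-1}\|+\|(H(k)-\zeta)^{-1}\Sigma^{-1}\|\le C/\eta,
\end{equation}
and the same is true for $H_L(k)$. Put $u=(H(k)-\zeta)^{-1}\phi$ and
$v=\Sigma^{-1}u$. Then
\[
\|v\|\le Ce^{5\ell},\qquad Tv=\Sigma\phi+i\eta\Sigma^2v .
\]

Let $\mathcal S$ be the set of sites with $\dist(k+n_3,Z)\le\ell^{-p}$. For
$n\notin\mathcal S$ the property $\mathcal P(\ell)$ gives a column $X$ with
$TX=P_n+E$, $\|X\|_\gamma\le e^\ell$ and $\|E\|_\gamma\le1/2$. From
$P_nv=X^*Tv-E^*v$ and $\eta e^\ell\le1/4$ we get
\[
\|v_n\|\le\tfrac34\sup_me^{-\gamma|m-n|^\beta}\|v_m\|
+e^{\ell-\gamma|n|^\beta},\qquad n\notin\mathcal S .
\]
We claim that for all $n$
\begin{equation}\label{decay}
\|v_n\|\le\Phi(n):=4e^{\ell-\gamma|n|^\beta}
+\|v\|\,e^{-\gamma\dist(n,\mathcal S)^\beta}.
\end{equation}
This is obvious on $\mathcal S$. Moreover,
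$e^{-\gamma|m-n|^\beta}\Phi(m)\le\Phi(n)$. Hence the finite number
$\varkappa=\sup_n(\|v_n\|-\Phi(n))_+$ satisfies
$\varkappa\le\frac34\varkappa$, and so it is zero.

The set of $k$ for which $\mathcal S$ meets the ball $|n|\le L$ has measure
at most $CL^3\ell^{1-p}$. For all other $k$, \eqref{decay} gives
$|g(k,\zeta)|\le\|v_0\|\le5e^\ell$, since $\gamma L^\beta\ge\ell^4$. This
proves (1).

Now let $k\in\mathcal K$ be arbitrary, and put $L_1=L/(\ell+1)$. By
\eqref{sparse} the ball $|n|\le L$ contains a shell $\rho<|n|\le\rho+L_1$
disjoint from $\mathcal S$. In the middle third of this shell \eqref{decay}
gives $\|v_n\|\le e^{-c\ell^4}$. Let $\chi$ be the projection onto the sites
$|n|\le\rho+L_1/2$. If the block $[Q,\chi]_{nn'}$ is non-zero, then either
$n'$ lies in the middle third or $|n-n'|\ge L_1/6$. Therefore, by Lemma
\ref{small},
\[
\|[Q,\chi]v\|\le e^{-c\ell^4}.
\]
On the other hand,
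$\Sigma(H(k)-\zeta)\chi u=\Sigma\phi+[Q,\chi]v$. Restricting this identity
to the ball and using \eqref{form} for $H_L(k)$, we see that
$\tilde u=(H_L(k)-\zeta)^{-1}\phi$ satisfies
$\|\chi u-\tilde u\|\le e^{-c\ell^4}$. As $\chi\phi=\phi$, we obtain
\begin{equation}\label{step1}
|g(k,\zeta)-(\tilde u,\phi)|\le e^{-c\ell^4}.
\end{equation}

Finally, expand $\tilde u=\sum_j\tilde u_j\otimes e_j$, where each
$\tilde u_j$ is a function on the ball $|n|\le L$. In this representation
$H_L(k)-\zeta$ has blocks $B_{jl}$ which vanish for $|j-l|>2$. The
second-order terms of $W$ have coefficients of size $O(\eps_0)$, so for
small $\eps_0$ and large $\ell$
\[
\sum_l\|B_{jl}-j\delta_{jl}I\|\le j/4+C(Lj^{1/2}+L^2)\le j/2,\qquad
j\ge L^3 .
\]
For these $j$ the equation $\sum_lB_{jl}\tilde u_l=0$ gives
$\|\tilde u_j\|\le\frac12\max_{|l-j|\le2}\|\tilde u_l\|$. Since
$\|\tilde u\|\le1/\eta$, it follows that
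\[
\|\tilde u_j\|\le\eta^{-1}2^{-(j-L^3)/2}.
\]
Thus the truncation $u^\circ$ of $\tilde u$ to $j\le2L^3$ satisfies
$\|(\mathsf M_\ell(k)-\zeta)u^\circ-\phi\|\le e^{-cL^3}$. Hence
$|(\tilde u,\phi)-g_\ell(k,\zeta)|\le\eta^{-1}e^{-cL^3}$. Together with
\eqref{step1} this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Apply Lemma \ref{alg} to $\mathsf M_\ell$ with $\delta=e^{-2\ell}$, and let
$\nu=\nu'+\nu''$ be the resulting decomposition. By Lemma \ref{approx} and
the trivial bound $|g_\ell(k,\lambda+i\delta)|\le1/\delta$, for every
$\lambda\in\mathcal I'$ we have
\[
\nu([\lambda-\delta,\lambda+\delta])
\le2\delta\int_{\mathcal K}|g_\ell(k,\lambda+i\delta)|\,dk
\le CL^3\ell^{1-p}+12e^{-\ell}.
\]
Since $d\le CL^6$ and $p\ge21A+3$, this yields
\begin{equation}\label{flat}
\nu''(\mathcal I')\le Cd^3L^3\ell^{1-p}\le C\ell^{21A+1-p}\le C\ell^{-2}.
\end{equation}

Let $\psi_\eta(x)=\pi^{-1}\eta(x^2+\eta^2)^{-1}$ be the Poisson kernel, and
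let $e^{-5\ell}\le\eta\le e^{-4\ell}$. Taking imaginary parts in Lemma
\ref{approx}(2) and integrating over $k$, we get
\[
|\mu*\psi_\eta-\nu*\psi_\eta|\le e^{-\ell}\quad\text{on }\mathcal I .
\]
By \eqref{flat},
\[
\|\nu''*\psi_\eta\|_{L_1(\mathcal I)}\le\nu''(\mathcal I')+C\eta
\le C\ell^{-2}.
\]
The density $f$ of $\nu'$ satisfies
\[
\|f(\cdot-x)-f\|_{L_1}\le\min\{2,\ Cd^3|x|/\delta\}
\le C(d^3|x|/\delta)^{1/2}.
\]
Therefore
\[
\|f*\psi_\eta-f\|_{L_1}\le C(d^3\eta/\delta)^{1/2}\le Cd^{3/2}e^{-\ell}.
\]
Combining these estimates, we arrive at
\[
\|\mu*\psi_\eta-f\|_{L_1(\mathcal I)}\le C\ell^{-2},\qquad
e^{-5\ell}\le\eta\le e^{-4\ell},
\]
where $f$ depends on $\ell$ but not on $\eta$.

Put $\eta_\ell=e^{-4\ell}$. The last bound applies to both $\eta_\ell$ and
$\eta_{\ell+1}$, so
\[
\|\mu*\psi_{\eta_{\ell+1}}-\mu*\psi_{\eta_\ell}\|_{L_1(\mathcal I)}
\le C\ell^{-2}
\]
for all large $\ell$. Thus $\mu*\psi_{\eta_\ell}$ converges in
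$L_1(\mathcal I)$. It also converges weakly to $\mu$. Hence $\mu$ is
absolutely continuous in the interior of $\mathcal I$. As
$\mathcal I\subset\mathcal O$ was arbitrary, the theorem follows.
\end{proof}

By the argument in Section \ref{s2} this proves Theorem \ref{t2}, and with
it Theorem \ref{t1}.

\end{document}
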